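\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\title[Fields of definition of congruence covers]{Finite group actions and fields of definition of congruence covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\mc}{\mathcal}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\dar}{\dashrightarrow}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\RCD}{RCD}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
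\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let $L$ be an integral local system with semisimple algebraic monodromy group on a smooth complex variety $X$. We prove that, for all large $N$, the finite cover $L/N \to X$ can be defined over a subfield of $\C(X)$ only if the adjoint local system of $L$ is itself defined over that subfield. For an arbitrary polarisable integral variation of Hodge structure this gives the lower bound conjectured by Brosnan and Fakhruddin, with essential dimension in place of essential dimension at $p$. It also shows that for large $N$ the level $N$ covers of $\mc{A}_g$ and $\mc{M}_g$ cannot be defined over any proper subfield of the function field. In particular, they are strongly incompressible in the sense of Reichstein.
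\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex variety with function field $K$ and let $E \to X$ be a finite \'etale cover. A field $F$ with $\C \subset F \subset K$ is a \emph{field of definition} of $E$ if the generic fibre of $E$ comes by base change from a finite \'etale $F$-scheme. The least transcendence degree of such a field is the \emph{essential dimension} $\ed(E)$, and $E$ is \emph{incompressible} if $\ed(E) = \dim(X)$. Allowing a preliminary extension of $K$ of degree prime to $p$ gives the essential dimension at $p$, written $\ed(E;p)$.

A finer problem is to describe the fields of definition themselves. For connected $E$, the coefficients of the minimal polynomial of any primitive element of $\C(E)/K$ generate one, so this is the classical question of how far an equation can be simplified by a Tschirnhaus transformation. If $E$ is connected and Galois with group $G$, a \emph{compression} of $E$ is a dominant equivariant rational map to a variety on which $G$ acts faithfully. Reichstein \cite{Rei} calls $E$ \emph{strongly incompressible} if every compression is birational; this holds if $K$ is the only field of definition. Strongly incompressible curves were studied by Garcia-Armas \cite{GA}, who noted the absence of examples in higher dimension.

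Farb, Kisin and Wolfson \cite{FKW} proved that many congruence covers of Shimura varieties are incompressible, even at $p$, by degenerating them at an ordinary prime, and Fakhruddin and Saini \cite{FS} treated some non-ordinary primes by using actions of finite group schemes. Other cases follow from fixed points at the boundary \cite{BF} or from prismatic cohomology \cite{FKW2}; see also \cite{KZ} for abelian varieties and \cite{Chen} for mixed Shimura varieties. The general expectation is a conjecture of Brosnan and Fakhruddin \cite[Conjecture 1]{BF}: if $\HH$ is an integral variation of Hodge structure whose period map has image of dimension $d$, then $\ed(\HH/p^k;p) \geq d$ whenever $p^k$ is large. The methods used so far for Shimura varieties need either a suitable boundary or control of the reduction modulo $p$, and neither is available for a general $\HH$. They also see only the transcendence degree of a field of definition.

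The main result of this paper (Theorem \ref{t:main}) is that, for large $N$, the reduction modulo $N$ of a local system with semisimple monodromy group has no unexpected fields of definition. A special case is the following (Corollary \ref{c:ag}).

\begin{thm} \label{t:i1}
Fix $g \geq 1$. For all sufficiently large $N$, the only field of definition of the level $N$ cover $\mc{A}_g[N] \to \mc{A}_g$ is $\C(\mc{A}_g)$. The same holds for $\mc{M}_g[N] \to \mc{M}_g$ if $g \geq 3$. In particular, $\mc{A}_g[N]$ and $\mc{M}_g[N]$ are strongly incompressible.
\end{thm}

Thus, however one writes down the modular equation of large level, its coefficients generate the entire field of modular functions. For general variations of Hodge structure we obtain the following (Theorem \ref{t:vhs}).

\begin{thm} \label{t:i2}
Let $\HH$ be a torsion-free polarisable integral variation of Hodge structure on $X$ and let $d$ be the dimension of the image of its period map. For all sufficiently large $N$, the adjoint variation of $\HH$ is defined over every field of definition of $\HH/N$. In particular, $\ed(\HH/N) \geq d$.
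\end{thm}

Here $\HH$ need not be of geometric origin, $X$ may be proper and $N$ need not be a prime power. The inequality is the one conjectured in \cite{BF}, but for $\ed$; we do not prove it for $\ed(\,\cdot\,;p)$. Behind both results is a finiteness theorem for all \'etale covers of $X$ at once (Theorem \ref{t:finite}), one form of which is as follows (Corollary \ref{c:simple}).

\begin{thm} \label{t:i3}
There are an integer $c$, depending only on $\dim(X)$, and a finite set $\mc{F}$ of subfields of $\C(X)$ with the following property. If $E \to X$ is a connected \'etale Galois cover whose group $G$ is nonabelian and simple of order greater than $c$, then every compression $E \dar Y$ can be followed by a compression $Y \dar W$ with $\C(W)^G \in \mc{F}$.
\end{thm}

Our starting point is the idea of Koll\'ar and Zhuang \cite{KZ} of studying the target of a compression by birational classification. In \S\ref{s:groups} we show that any finite group action has a quotient of general type whose kernel is solvable up to bounded pieces. The difficult case is Kodaira dimension zero, where we apply the rescaling method of Fukaya and Yamaguchi \cite{FY} to a singular Ricci-flat metric. In \S\ref{s:finite} we show that the quotients of general type of all the \'etale covers of $X$ give rise to only finitely many subfields of $\C(X)$. This extends the Iitaka--Severi theorem \cite{Mae,HM} from one variety to a tower of covers. In \S\ref{s:descent} we use strong approximation to pass from descent modulo infinitely many $N$ to descent of the local system, and \S\ref{s:covers} contains the applications.

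We use the nonvanishing and abundance theorems of the recent preprint \cite{OA}. They enter only through Theorem \ref{t:mmp}, which is classical in the range needed when $\dim(X) \leq 3$.

\subsection{Notation}

Varieties are irreducible and quasiprojective over $\C$, and all subfields contain $\C$. Throughout, $X$ is a smooth variety of dimension $n$ and $K = \C(X)$. A finitely generated field is \emph{of general type} if its smooth projective models are; this includes $\C$.

A \emph{model} of a subfield $F \subset K$ is a smooth surjection $f:U \to Z$, with $U \subset X$ dense open and $Z$ a smooth variety, such that $f^*\C(Z) = F$. By descent, $h \in K$ lies in $F$ if and only if its two pullbacks to $U \times_Z U$ agree. A local system or variation of Hodge structure is \emph{defined over $F$} if, for some model, its restriction to $U$ is pulled back from $Z$. It is then defined over every larger subfield.

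A group \emph{satisfies} a word $w$ in a free group if $w$ vanishes identically on it. A \emph{law} is a non-trivial word.

\section{Finite group actions and varieties of general type} \label{s:groups}

We say that a finite group has \emph{length at most $c$} if it has a subnormal series with at most $c$ factors, each of which is abelian or of order at most $c$. This property passes to subgroups, and length is subadditive in extensions. All groups of length at most $c$ satisfy a common law $w_c$: put $w_1 = [x,y]^{c!}$ and $w_{j+1} = [w_j, w_j']^{c!}$, where $w_j'$ is a copy of $w_j$ in new variables.

\subsection{Spaces of nonnegative Ricci curvature}

We need the following standard facts about $\RCD(0,m)$ spaces, i.e., metric measure spaces with nonnegative Ricci curvature and dimension at most $m$ in the synthetic sense. Except where indicated they are collected, with references, in \cite[\S2]{DSZZ}.
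\begin{enumerate}
\item[(a)] The class is closed under rescaling and, by \cite{GKMS}, under quotients by finite groups of measure preserving isometries. Any sequence $(S_i,p_i,G_i)$ of pointed spaces in the class, with closed groups of isometries, subconverges in the equivariant Gromov--Hausdorff sense to such a triple $(S,p,G)$, and then $S_i/G_i \to S/G$.
\item[(b)] Each $S$ has a dimension $k = \dim(S) \leq m$, such that at almost every point the only tangent cone is $\R^k$. Its isometry group is a Lie group.
\item[(c)] If, in (a), $S/G$ has $\R^k$ as a metric factor, then $S = \R^k \times S'$ with $G$ acting only on $S'$. Moreover, $\dim(S) > k$ unless $S'$ is a point.
\item[(d)] If $(S_i,p_i) \to (\R^k,0)$, then for large $i$ there are sets $P_i \subset B_1(p_i)$ of positive measure such that, for any $q_i \in P_i$ and $\lambda_i \to \infty$, every limit of $(\lambda_i S_i,q_i)$ has $\R^k$ as a metric factor.
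\end{enumerate}
For (d), take harmonic $\delta_i$-splitting maps to $\R^k$ on $B_3(p_i)$, with $\delta_i \to 0$. By the weak type inequality for the maximal function, they are $\delta_i'$-splitting maps, with $\delta_i' \to 0$, on all balls of radius at most $1$ around most points of $B_1(p_i)$. Such maps force the limit to split.

The proof of the next proposition follows the reverse induction of \cite{FY}. For fundamental groups, which act freely, a sharper result is proved in \cite{DSZZ}.

\begin{prop} \label{p:isom}
For each $m$ there is an integer $c$ with the following property. Let $G$ be a finite group of measure preserving isometries of a compact $\RCD(0,m)$ space, acting freely outside a null set. Then $G$ has length at most $c$.
\end{prop}

\begin{proof}
Call a sequence $(S_i,p_i,G_i)$ of pointed actions as in the statement \emph{small} if, for every $R$, the supremum of $d(gx,x)$ over $g \in G_i$ and $x \in B_R(p_i)$ tends to $0$. We claim that if the sequence is small and $(S_i,p_i)$ converges to a space of dimension $k$, then the lengths of the $G_i$ are bounded along a subsequence. This suffices, since any sequence becomes small, with limit a point, after rescaling so that the diameters tend to $0$.

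We use descending induction on $k$, the claim being vacuous for $k > m$. We may assume that all $G_i$ are non-trivial. Move the base points so that they converge to a point with tangent cone $\R^k$ and rescale by factors tending to infinity sufficiently slowly. The sequence is then still small and $(S_i,p_i) \to (\R^k,0)$, so also $S_i/G_i \to \R^k$.

Apply (d) to $S_i/G_i$ and choose $q_i \in B_1(p_i)$ which lies over $P_i$ and is not fixed by $G_i$. Let $1/\lambda_i$ be the diameter of $G_iq_i$, so $\lambda_i \to \infty$. After passing to a subsequence, $(\lambda_iS_i,q_i,G_i) \to (S,q,G)$. The orbit $Gq$ has diameter $1$, so $G$ is a non-trivial compact Lie group. Since $S/G$ has $\R^k$ as a factor, (c) gives $\dim(S) > k$.

Embed $G$ in a unitary group $\mathrm{U}(s)$. Every element of $G_i$ moves $q_i$ by at most $1$ in $\lambda_iS_i$, so the equivariant approximations $\psi_i:G_i \to G$ are defined on all of $G_i$, and $\|\psi_i(gh) - \psi_i(g)\psi_i(h)\| \to 0$ uniformly in $g,h$. By Kazhdan's theorem \cite{Kaz} there are homomorphisms $\psi_i':G_i \to \mathrm{U}(s)$ with $\|\psi_i' - \psi_i\| \to 0$ uniformly. Their images have bounded length by Jordan's theorem. Their kernels form a small sequence on $(\lambda_iS_i,q_i)$, so by induction they have bounded length along a subsequence. The claim follows.
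\end{proof}

\subsection{Singular Ricci-flat metrics}

Let $Y$ be a projective variety of dimension $m$ with canonical singularities and $K_Y \sim_{\Q} 0$, and let $Y^o$ be its smooth locus. By \cite{EGZ}, each ample class contains a unique positive current $\omega$ with bounded local potentials which is a Ricci-flat K\"ahler metric on $Y^o$. The following is contained in the work of Guo, Song and Sturm \cite{GSS}. We give a short direct proof of the case we need.

\begin{prop} \label{p:rcd}
The metric completion of $(Y^o,\omega)$, with the measure $\omega^m$, is a compact $\RCD(0,2m)$ space.
\end{prop}

\begin{proof}
By \cite{GPSS} the completion is compact and satisfies a Sobolev inequality, and $W^{1,2}$-eigenfunctions of the Laplacian are bounded. By Honda's criterion, in the form given in \cite[\S2.1]{Sz}, it suffices to show that any such eigenfunction $u$, say $\Delta u = -\lambda u$, has bounded gradient.

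Let $\wt{Y} \to Y$ be a resolution such that $\wt{Y} \setminus Y^o$ is the support of an effective exceptional divisor $D$. Fix a K\"ahler form $\theta$ on $\wt{Y}$ and put $\psi = \log|s_D|^2 \leq 0$. The construction of $\omega$ in \cite{EGZ} exhibits it as a locally smooth limit on $Y^o$ of K\"ahler metrics $\omega_j$ on $\wt{Y}$ of bounded volume, and gives Tsuji's estimate $\omega \geq C^{-1}e^{C\psi}\theta$.

Choose a smooth $\xi:\R \to [0,1]$ which is $0$ on $(-\infty,-2]$ and $1$ on $[-1,\infty)$, and for $T > 1$ set $\chi_T = \xi(\psi/T)$. Then
\begin{equation} \label{e:cut}
 \sup|\nabla\chi_T|^2 \leq e^{C'T}, \qquad T\int|\nabla\chi_T|^2\,\omega^m \to 0 \quad (T \to \infty).
\end{equation}
The first bound follows from Tsuji's estimate. For the second, let $\Xi(s) = \int_{-\infty}^s(\xi')^2$ and let $\Theta$ be the smooth form on $\wt{Y}$ equal to $-dd^c\psi$ on $Y^o$. By Stokes' theorem,
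\[
 T\int d\chi_T \wedge d^c\chi_T \wedge \omega^{m-1} = \int \Xi(\psi/T)\,\Theta \wedge \omega^{m-1}.
\]
As $\omega$ has bounded potentials, the right side tends to a multiple of $D \cdot [\omega]^{m-1}$, which is zero because $D$ is exceptional.

We next show that $\partial\bar\partial u \in L^2$. Solve $(\Delta_{\omega_j} - 1)u_j = -(\lambda+1)u$ on $\wt{Y}$. By the maximum principle the $u_j$ are uniformly bounded, hence so are the $\Delta_{\omega_j}u_j$. Integration by parts on the compact K\"ahler manifold $(\wt{Y},\omega_j)$ then bounds $\|\partial\bar\partial u_j\|_{L^2(\omega_j)}$. A subsequence of the $u_j$ converges locally smoothly on $Y^o$ to a bounded $u'$ with $(\Delta - 1)(u' - u) = 0$. Testing against $\chi_T^2(u'-u)$ and using \eqref{e:cut} gives $u' = u$. Thus $\partial\bar\partial u \in L^2$.

Now regard $\alpha = \partial u$ as a section of the holomorphic cotangent bundle, with Chern connection $\nabla' + \nabla''$. We know that $\alpha, \nabla''\alpha \in L^2$ and we claim that $\nabla'\alpha \in L^2$. Put $t = |\alpha|^2$ and, for $M \geq 1$ and $0 < \epsilon < 1$,
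\[
 w(t) = \min\{1,(t/M)^{\epsilon-1}\}, \qquad Q(v) = w(t)|v|^2 + w'(t)|\langle v,\alpha\rangle|^2 .
\]
Then $Q(v) \leq |v|^2$, with equality where $t < M$, and
\[
 w^2|\langle v,\alpha\rangle|^2 \leq \epsilon^{-1}wt\,Q(v) \leq \epsilon^{-1}Mt^{\epsilon}Q(v).
\]
Since $\omega$ is Ricci-flat, the curvature of the cotangent bundle has zero wedge product with $\omega^{m-1}$. Hence, up to a non-zero constant,
\[
 d\big(w(t)\operatorname{Im}\langle\nabla\alpha,\alpha\rangle\big) \wedge \omega^{m-1} = \big(Q(\nabla'\alpha) - Q(\nabla''\alpha)\big)\,\omega^m .
\]
Multiplying by $\chi_T^2$, integrating by parts and using the Cauchy--Schwarz inequality, we get
\[
 \int\chi_T^2\,Q(\nabla'\alpha) \leq 3\|\nabla''\alpha\|_{L^2}^2 + C_mM\epsilon^{-1}\int|\nabla\chi_T|^2\,t^{\epsilon}.
\]
Take $\epsilon = 1/T$. By H\"older's inequality and \eqref{e:cut}, the last term is at most
\[
 C_mMT\,\big(e^{C'T}\|\alpha\|_{L^2}^2\big)^{1/T}\Big(\int|\nabla\chi_T|^2\Big)^{1-1/T},
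\]
which tends to $0$ as $T \to \infty$. So the integral of $|\nabla'\alpha|^2$ over $\{t < M\}$ is at most $3\|\nabla''\alpha\|_{L^2}^2$ for every $M$, proving the claim.

It follows that $h = |\nabla u|$ and $\nabla h$ lie in $L^2$. Bochner's formula gives $\Delta h \geq -\lambda h$ weakly on $Y^o$. By \eqref{e:cut} we may test this against the bounded functions $\min(h,M)^q$, $q \geq 1$, and Moser iteration with the Sobolev inequality shows that $h$ is bounded.
\end{proof}

\subsection{Quotients of general type}

\begin{thm}[\cite{OA}] \label{t:mmp}
Let $Y$ be a smooth projective variety. If $Y$ is not uniruled then $\kappa(Y) \geq 0$. If $\kappa(Y) = 0$ then $Y$ is birational to a $\Q$-factorial terminal projective variety $Y_0$ with $K_{Y_0} \sim_{\Q} 0$.
\end{thm}

The first assertion is the nonvanishing theorem of \cite{OA} combined with \cite{BDPP}. Nonvanishing implies the existence of minimal models \cite{Has}, so the second follows from the abundance theorem of \cite{OA}.

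\begin{lem} \label{l:jordan}
Let $Y$ be a smooth projective variety which is rationally connected or has Kodaira dimension zero. Then the length of a finite group $G$ of birational automorphisms of $Y$ is bounded in terms of $\dim(Y)$.
\end{lem}

\begin{proof}
In the rationally connected case $G$ has a normal abelian subgroup of bounded index, by Prokhorov--Shramov \cite{PS} and Birkar \cite{Bir}. Otherwise take $Y_0$ as in Theorem \ref{t:mmp}. It is a minimal model, so $G$ acts on it by isomorphisms in codimension one. The sum $H$ of the translates of an effective ample divisor is therefore big and $G$-invariant. By \cite{BCHM}, applied to $(Y_0,\epsilon H)$, its section ring is finitely generated. The $\operatorname{Proj}$ of this ring is a birational contraction $Y_1$ of $Y_0$, so it has canonical singularities and $K_{Y_1} \sim_{\Q} 0$.

The group $G$ acts faithfully and regularly on $Y_1$, preserving an ample class. By uniqueness it preserves the Ricci-flat metric in this class, and it acts freely on a dense Zariski open set. Now apply Propositions \ref{p:rcd} and \ref{p:isom}.
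\end{proof}

\begin{prop} \label{p:gt}
For each $n$ there is an integer $c(n)$ with the following property. If a finite group $G$ acts faithfully on a finitely generated field over $\C$ of transcendence degree at most $n$, then there is a $G$-stable subfield $M$ of general type such that the kernel of the action on $M$ has length at most $c(n)$.
\end{prop}

\begin{proof}
Let $Y$ be a smooth projective model of the field; we may assume it is not of general type. Let $Y \dar Y'$ be the maximal rationally connected fibration if $Y$ is uniruled, and the Iitaka fibration otherwise. The latter exists by Theorem \ref{t:mmp}. In either case $\C(Y')$ is $G$-stable and $\dim(Y') < \dim(Y)$. The kernel $H$ of the action on $\C(Y')$ acts faithfully on the function field of the geometric generic fibre. This fibre is rationally connected or of Kodaira dimension zero, over a field isomorphic to $\C$, so $H$ has bounded length by Lemma \ref{l:jordan}. We conclude by induction, applied to the action of $G/H$ on $\C(Y')$.
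\end{proof}

\section{A finiteness theorem for subfields} \label{s:finite}

We call a subfield $F \subset K$ \emph{distinguished} if there are a connected finite \'etale cover $\wt{X} \to X$ and a subfield $M \subset \C(\wt{X})$ of general type which is a finite Galois extension of $F$. No bound is imposed on the degree of $\wt{X}$ or of $M/F$.

\begin{lem} \label{l:unram}
Let $F$ and $M$ be as above and let $U \to Z$ be any model of $F$. Then the normalisation of $Z$ in $M$ is \'etale over $Z$.
\end{lem}

\begin{proof}
Its pullback to $U$ is normal and finite over $U$. The generic fibre is a disjoint union of copies of $\operatorname{Spec}(MK)$, and $MK \subset \C(\wt{X})$, so the pullback is \'etale. The lemma follows since $U \to Z$ is faithfully flat.
\end{proof}

Fix a smooth projective compactification $\ov{X}$ of $X$ whose boundary $D$ is a simple normal crossings divisor.

\begin{lem} \label{l:bound}
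There is a line bundle $\mc{H}$ on $\ov{X}$ such that every distinguished subfield is generated by the ratios of the non-zero elements of a subspace of $H^0(\ov{X},\mc{H})$.
\end{lem}

\begin{proof}
Let $F$ be distinguished, of transcendence degree $d > 0$. Let $W$ be a smooth projective model of $M$ on which $Q = \Gal(M/F)$ acts regularly. Then $K_W$ is the pullback of $K_{W/Q} + \Delta$, where $(W/Q,\Delta)$ is klt and the coefficients of $\Delta$ have the form $1 - 1/e$. By Hacon--McKernan--Xu \cite[Theorem 1.3]{HMX}, there is $m_d$, depending only on $d$, such that $|\lfloor m_d(K_{W/Q} + \Delta)\rfloor|$ defines a birational map. In other words, $F$ is generated by the ratios of elements of
\[
 V = H^0(W,m_dK_W)^Q \subset (\Omega^d_F)^{\otimes m_d} \subset (\Omega^d_K)^{\otimes m_d}.
\]

The elements of $V$ are regular at all codimension one points of the normalisation of $\ov{X}$ in $\wt{X}$, since the rational map to $W$ is defined there. At such points logarithmic differentials are pulled back from $\ov{X}$. Hence $V$ consists of global sections of the fixed vector bundle
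\[
 \mc{E} = \bigoplus_{j=1}^n \big(\Omega^j_{\ov{X}}(\log D)\big)^{\otimes m_j}.
\]
Choose $\mc{H}$ such that $\mc{E}^{\vee} \otimes \mc{H}$ is globally generated. Some map $\mc{E} \to \mc{H}$ is non-zero on the $K$-line spanned by $V$, and it embeds $V$ in $H^0(\ov{X},\mc{H})$ without changing ratios.
\end{proof}

We will use the Iitaka--Severi theorem (\cite{Mae}, \cite[Corollary 1.4]{HM}): a finitely generated field over $\C$ has only finitely many subfields of general type.

\begin{thm} \label{t:finite}
There are only finitely many distinguished subfields of $K$.
\end{thm}

\begin{proof}
Let $r = h^0(\ov{X},\mc{H})$ and let $P$ be the variety of tuples $t = (s_0,\dots,s_r)$ of sections of $\mc{H}$ with $s_0 \neq 0$. Put $F_t = \C(s_1/s_0,\dots,s_r/s_0)$ and let $\Sigma$ be the set of $t$ for which $F_t$ is distinguished. Suppose the theorem fails. By Lemma \ref{l:bound} there is then a minimal closed subset $T \subset P$ such that $F_t$ takes infinitely many values on $\Sigma \cap T$. It is irreducible and $\Sigma \cap T$ is dense in it. We show that $F_t$ is constant on a dense open subset of $T$, which contradicts minimality.

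Consider the rational map $X \times T \dar \mathbb{A}^r \times T$ given by the $s_i/s_0$. After shrinking $T$, which we may then assume smooth, it restricts to a smooth surjection $\phi:\mc{U} \to \mc{Z}$ over $T$, with $\mc{U} \subset X \times T$ open, such that each $\phi_t$ is a model of $F_t$. By resolution of singularities and generic smoothness, we may also assume that $\mc{U}$ and $\mc{Z}$ are complements of relative normal crossings divisors in smooth projective $T$-schemes $\ov{\mc{U}}$ and $\ov{\mc{Z}}$. In particular, they are topological fibre bundles over $T$.

Choose $t_0 \in \Sigma \cap T$, with corresponding $\wt{X}$ and $M$, and a small ball $\Omega \subset T$ around $t_0$. By Lemma \ref{l:unram}, $M$ defines an \'etale Galois cover of $\mc{Z}_{t_0}$ to which the map $\mc{U}_{t_0} \times_X \wt{X} \to \mc{Z}_{t_0}$ lifts. Over $\Omega$ the inclusions of the fibres are homotopy equivalences. So this cover extends to a Galois cover $\mc{W} \to \mc{Z}_{\Omega}$ and the lift extends to $\mc{U}_{\Omega} \times_X \wt{X} \to \mc{W}$. By Riemann's existence theorem everything is algebraic on each fibre. We thus obtain subfields
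\[
 M_t = \C(\mc{W}_t) \subset \C(\wt{X}), \qquad t \in \Omega,
\]
with $M_t$ finite and Galois over $F_t$.

The normalisation of $\ov{\mc{Z}}_{\Omega}$ in $\mc{W}$ is, locally on the source, the product of a toric singularity with an open subset of $\Omega$. After shrinking $\Omega$, its functorial resolution is therefore a smooth projective family over $\Omega$. By invariance of plurigenera \cite{Siu}, every $M_t$ is of general type. The Iitaka--Severi theorem for $\C(\wt{X})$ now shows that there are finitely many $M_t$. Each has a finite automorphism group over $\C$, so $F_t$ takes finitely many values on $\Omega$.

One of these values, say $F_{t_1}$, is taken on a Zariski dense subset of $T$. The conditions $F_{t_1} \subset F_t$ and $F_t \subset F_{t_1}$ are constructible in $t$: they say that the two pullbacks of the generators agree on $\mc{U}_t \times_{\mc{Z}_t} \mc{U}_t$, resp.\ on $\mc{U}_{t_1} \times_{\mc{Z}_{t_1}} \mc{U}_{t_1}$. Hence $F_t = F_{t_1}$ on a dense open subset of $T$.
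\end{proof}

\begin{cor} \label{c:simple}
Theorem \ref{t:i3} holds with $c = c(n)$ and $\mc{F}$ the set of distinguished subfields.
\end{cor}

\begin{proof}
Apply Proposition \ref{p:gt} to $\C(Y)$ and let $W$ be a model of $M$ with a regular $G$-action. A nonabelian simple group of length at most $c$ has order at most $c$, so $G$ acts faithfully on $W$. The field $M^G$ is distinguished by definition.
\end{proof}

For arbitrary covers we have the following.

\begin{prop} \label{p:structure}
Let $E \to X$ be a finite \'etale cover, $\wt{K}/K$ its splitting field and $F'$ a field of definition of $E$. Then there are a distinguished subfield $F \subset F'$ and a finite Galois extension $M \subset \wt{K}$ of $F$, of general type, such that $\Gal(\wt{K}/MK)$ has length at most $c(n)$.
\end{prop}

\begin{proof}
Let $\wt{F}'$ be the splitting field of a descent of $E$ to $F'$ and let $G' = \Gal(\wt{F}'/F')$. Then $\wt{K} = \wt{F}'K$, so $\Gal(\wt{K}/K)$ is a subgroup of $G'$. Let $M \subset \wt{F}'$ be given by Proposition \ref{p:gt} for the action of $G'$, and put $F = M^{G'}$. The group $\Gal(\wt{K}/MK)$ lies in the kernel of the action of $G'$ on $M$.
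\end{proof}

\section{Descending local systems} \label{s:descent}

For a homomorphism $\rho:A \to \GL_r(\Z)$, let $A(N)$ be the kernel of $\rho$ modulo $N$. Let $\G$ be the identity component of the Zariski closure of $\rho(A)$ over $\Q$ and let $\g$ be its Lie algebra.

We use strong approximation \cite{Wei,Nori} in the following form. If the Zariski closure of a subgroup $\Lambda \subset \GL_s(\Z)$ has semisimple identity component $\mathbf{M}$, with simply connected cover $\wt{\mathbf{M}}$, then the closure of $\Lambda$ in $\GL_s(\widehat{\Z})$ contains the image of an open subgroup of $\wt{\mathbf{M}}(\mathbb{A}_f)$.

\begin{lem} \label{l:extend}
Suppose $\G$ is semisimple and let $f:A \to B$ be a homomorphism whose image has finite index. Suppose there are a law $w$, integers $N_i \to \infty$ and normal subgroups $B_i \subset B$ such that, with $A_i = f^{-1}(B_i)$,
\begin{enumerate}
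\item $[A(N_i),A(N_i)] \subset A_i$, and
\item the image of $A_i$ in $\GL_r(\Z/N_i)$ satisfies $w$.
\end{enumerate}
Then there is a homomorphism $\alpha:B \to \Aut(\g)$ with $\alpha \circ f = \Ad \circ \rho$.
\end{lem}

\begin{proof}
For $b \in B$ set
\[
 A_b = \{(a,a') \in A \times A : f(a') = bf(a)b^{-1}\}, \qquad \Lambda_b = (\rho \times \rho)(A_b),
\]
and let $\mathbf{M}_b \subset \G \times \G$ be the identity component of the Zariski closure of $\Lambda_b$. Both projections of $A_b$ have finite index in $A$, so both projections $\mathbf{M}_b \to \G$ are surjective. It follows that $\mathbf{M}_b$ is semisimple.

We claim that the first projection is an isogeny. Let $1 \times \mathbf{N}$ be the identity component of its kernel, so that $\mathbf{N}$ is a connected normal subgroup of $\G$. By strong approximation, the closure of $\Lambda_b$ in $\GL_r(\widehat{\Z})^2$ contains $1 \times \Theta$, where $\Theta \subset \GL_r(\Z)$ is the image of a congruence subgroup of $\wt{\mathbf{N}}(\Q)$. The group $\rho(A) \cap \G(\Q)$ has discrete and Zariski dense image in each $\Q$-simple quotient of $\G$, so none of these is compact over $\R$. By the Borel density theorem $\Theta$ is Zariski dense in $\mathbf{N}$, and hence so is $[\Theta,\Theta]$.

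Given $i$ and $\theta_1,\theta_2 \in \Theta$, choose $(a_j,a_j') \in A_b$ with $\rho(a_j) \equiv 1$ and $\rho(a_j') \equiv \theta_j$ modulo $N_i$. By (1), $[a_1,a_2] \in A_i$. As $B_i$ is normal in $B$, also $[a_1',a_2'] \in A_i$. By (2), $[\Theta,\Theta]$ therefore satisfies $w$ modulo $N_i$, and since $N_i \to \infty$ it satisfies $w$. By the Tits alternative it is virtually solvable. Thus $\mathbf{N}$ is trivial, proving the claim.

The Lie algebra of $\mathbf{M}_b$ is therefore the graph of an automorphism $\alpha(b)$ of $\g$. It is normalised by $\Lambda_b$, so
\[
 \Ad\rho(a') = \alpha(b)\,\Ad\rho(a)\,\alpha(b)^{-1} \qquad \text{for all } (a,a') \in A_b .
\]
An automorphism of $\g$ commuting with $\Ad\G$ is trivial, so $\alpha(b)$ is determined by these identities, even if $a$ is restricted to a subgroup of finite index. This gives $\alpha(b_1b_2) = \alpha(b_1)\alpha(b_2)$. Since $(a,a_0aa_0^{-1}) \in A_{f(a_0)}$ for all $a$, it also gives $\alpha(f(a_0)) = \Ad\rho(a_0)$.
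\end{proof}

Now let $L$ be a local system of free $\Z$-modules of rank $r$ on $X$, with monodromy $\rho:\pi = \pi_1(X) \to \GL_r(\Z)$. Its \emph{adjoint local system} $\g_L$ is the local system of Lie algebras over $\Q$ given by $\Ad \circ \rho$ on $\g$. We say that a finite \'etale cover $E \to X$, whose monodromy has kernel $\pi_E$, has \emph{level $N$} if
\[
 [\pi_E,\pi_E] \subset \pi(N) \quad \text{and} \quad [\pi(N),\pi(N)] \subset \pi_E .
\]
The basic example is $E = L/N$, for which $\pi_E = \pi(N)$. The definition allows the usual variants, which differ from this one by scalars. Our main theorem is the following.

\begin{thm} \label{t:main}
Suppose that $\G$ is semisimple. Then there is an integer $N_0$ such that, for all $N \geq N_0$, the local system of Lie algebras $\g_L$ is defined over every field of definition of every cover of level $N$.
\end{thm}

\begin{proof}
Otherwise there are covers $E_i$ of levels $N_i \to \infty$, and fields of definition $F_i'$ of $E_i$ over which $\g_L$ is not defined. Proposition \ref{p:structure} gives distinguished subfields $F_i \subset F_i'$ and Galois extensions $M_i/F_i$. By Theorem \ref{t:finite} we may assume that $F_i = F$ is independent of $i$.

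Choose a model $f:U \to Z$ of $F$ and put $A = \pi_1(U)$, $B = \pi_1(Z)$. The map $A \to \pi$ is surjective, and $f_*:A \to B$ has image of finite index because $f$ is dominant. By Lemma \ref{l:unram}, $M_i$ corresponds to a normal subgroup $B_i \subset B$. Its inverse image $A_i \subset A$ corresponds to $M_iK$. Hence $A_i$ contains the inverse image of $\pi_{E_i}$, with quotient of length at most $c(n)$.

All these quotients satisfy one law $v$. Since $E_i$ has level $N_i$, conditions (1) and (2) of Lemma \ref{l:extend} hold with $w = [v,v']$, where $v'$ is a copy of $v$ in new variables. So $\g_L$ is defined over $F$, and therefore over $F_i'$, a contradiction.
\end{proof}

\section{Strong incompressibility of congruence covers} \label{s:covers}

\subsection{Variations of Hodge structure}

Let $\HH$ be a torsion-free polarisable integral variation of Hodge structure on $X$. By theorems of Deligne and Andr\'e \cite{And}, the group $\G$ is semisimple and normal in the generic Mumford--Tate group. Thus $\g_{\HH}$ is a subvariation of $\operatorname{End}(\HH_{\Q})$, which we call the \emph{adjoint variation}.

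\begin{thm} \label{t:vhs}
Let $d$ be the dimension of the image of the period map of $\HH$. For all large $N$, if $F$ is a field of definition of a cover of level $N$, then the variation of Hodge structure $\g_{\HH}$ is defined over $F$, and $F$ has transcendence degree at least $d$.
\end{thm}

\begin{proof}
By Theorem \ref{t:main} there is a model $f:U \to Z$ of $F$ along which the local system of Lie algebras $\g_{\HH}$ descends. On a connected component of a fibre of $f$, the monodromy of $\HH$ centralises $\G$, so it is finite. By the theorem of the fixed part \cite[Theorem 7.22]{Sch} the period map is constant on this component. Hence $\dim(Z) \geq d$; compare Nori's result in \cite[Appendix A]{BF}.

As $f$ is a surjective submersion, it remains to show that the two pullbacks of the Hodge decomposition to a connected component $R$ of $U \times_Z U$ agree. The projections $R \to U$ are dominant. After replacing $R$ by a finite cover, its monodromy on $\g$ is therefore Zariski dense in $\Ad\G$. The simple ideals $\g_j$ of $\g_{\C}$ then give pairwise non-isomorphic irreducible local systems on $R$.

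At any point, each of the two Hodge decompositions is a grading of the semisimple Lie algebra $\g_{\C}$, so it is given by an inner derivation. This derivation preserves each $\g_j$ and has trace zero on it. View the projector $e_j$ onto $\g_j$ as a flat map from the first variation to the second. By the theorem of the fixed part its Hodge components are flat. They are endomorphisms of $\g_j$, so they are multiples of $e_j$. Thus $e_j$ has pure type $(k,-k)$, which means that the two derivations differ on $\g_j$ by a scalar. Taking traces shows that they agree.
\end{proof}

This proves Theorem \ref{t:i2}.

\begin{rem}
The bound is sharp. By \cite{BBT} the period map is algebraic, and the monodromy of a connected component of a general fibre is a finite normal subgroup of the monodromy group of $\HH$. If the latter has no non-trivial finite normal subgroup, then $\HH$ is defined over a field of transcendence degree $d$, so $\ed(\HH/N) = d$ for all large $N$.
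\end{rem}

\subsection{Locally symmetric varieties and moduli of curves}

Let $(\G,\mc{D})$ be a connected Shimura datum with $\G$ adjoint, and let $\Gamma \subset \G(\Q)^+$ be an arithmetic subgroup. Suppose we are given a surjection $\pi_1(X) \to \Gamma$ and an equivariant holomorphic map from the universal cover of $X$ to $\mc{D}$, inducing a morphism $X \to \Gamma\backslash\mc{D}$. For example, $X$ can be the open subset of $\Gamma\backslash\mc{D}$ over which $\Gamma$ acts freely. We define levels using any $\Gamma$-stable lattice in a faithful rational representation of $\G$.

\begin{cor} \label{c:lsv}
For all large $N$, every field of definition $F$ of a cover of level $N$ contains the function field of the image of $X$ in $\Gamma'\backslash\mc{D}$, for some group $\Gamma' \subset \Aut(\mc{D})$ containing $\Gamma$ with finite index. In particular, if $\Gamma$ is a maximal discrete subgroup of $\Aut(\mc{D})$ and $X \to \Gamma\backslash\mc{D}$ is generically injective, then $F = K$.
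\end{cor}

\begin{proof}
The lattice underlies a polarisable variation of Hodge structure on $X$, whose monodromy is Zariski dense in $\G$. We identify $\mc{D}$ with a $\G(\R)^+$-orbit of Hodge structures on $\g_{\R}$; it is a connected component of its $\Aut(\g_{\R})$-orbit.

By Theorem \ref{t:vhs}, the adjoint variation descends along a model $f:U \to Z$ of $F$, with monodromy $\alpha:\pi_1(Z) \to \Aut(\g)$. The universal cover of $Z$ is connected, so its period map takes values in $\mc{D}$. This map is $\alpha$-equivariant, so the image of $\alpha$ preserves $\mc{D}$. Let $\Gamma'$ be the resulting group of holomorphic automorphisms of $\mc{D}$. It contains $\Gamma$ with finite index, and the morphism $U \to \Gamma'\backslash\mc{D}$ is constant on the fibres of $f$. Rational functions on its image therefore pull back into $F$.
\end{proof}

\begin{cor} \label{c:ag}
Theorem \ref{t:i1} holds.
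\end{cor}

\begin{proof}
Take $\Gamma = \Sp_{2g}(\Z)/\{\pm1\}$, which is a maximal discrete group of automorphisms of the Siegel upper half space \cite{Ram}, and the lattice $\operatorname{End}(\Z^{2g})$. Let $X$ be the open subset of $\mc{A}_g$ over which $\Gamma$ acts freely, or the locus in $\mc{M}_g$ of curves without automorphisms. In the second case $\pi_1(X) \to \Sp_{2g}(\Z)$ is surjective, and $X \to \mc{A}_g$ is injective by Torelli's theorem.

The group $\pi(N)$ consists of the elements acting on $(\Z/N)^{2g}$ by scalars. For the usual level $N$ cover $E$, the group $\pi_E$ is contained in $\pi(N)$ with abelian quotient, so $E$ has level $N$ in our sense. By Corollary \ref{c:lsv}, $K$ is its only field of definition when $N$ is large.

Finally, let $G$ be the Galois group of $E$ and let $E \dar Y$ be a compression. Then $\C(Y)^G$ is a field of definition, so it equals $K$. Both $\C(Y)$ and $\C(E)$ then have degree $|G|$ over $K$, so they are equal.
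\end{proof}

\begin{rem}
$ $
\begin{enumerate}
\item Some lower bound on $N$ is necessary. The curve $\mc{A}_1[5]$ is rational and has $A_5$-equivariant self-maps of degree greater than one. Our proof does not give an explicit $N_0$.
\item Strong incompressibility fails for abelian monodromy. The cover $[N]$ of an abelian variety is incompressible for $N \geq 2$ \cite{KZ}, but it is its own pullback along $[N+1]$, so it is defined over an infinite decreasing chain of subfields.
\item The constant $N_0$ depends on $X$. Applying Theorem \ref{t:vhs} to a generically finite cover of $X$ shows that no fixed extension of $K$ lowers $\ed(\HH/N)$ below $d$ for infinitely many $N$. The conjecture of \cite{BF} allows an extension of degree prime to $p$ which varies with the level. Lemma \ref{l:bound} gives no uniform control over such extensions, so that conjecture is not settled here.
\end{enumerate}
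\end{rem}

\begin{thebibliography}{99}

\bibitem{And} Y.~Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992).

\bibitem{BBT} B.~Bakker, Y.~Brunebarbe and J.~Tsimerman, \emph{o-minimal GAGA and a conjecture of Griffiths}, Invent. Math. 232 (2023).

\bibitem{Bir} C.~Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. 193 (2021).

\bibitem{BCHM} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem{BDPP} S.~Boucksom, J.-P.~Demailly, M.~P\u{a}un and T.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).

\bibitem{BF} P.~Brosnan and N.~Fakhruddin, \emph{Fixed points, local monodromy, and incompressibility of congruence covers}, arXiv:2007.01752.

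\bibitem{Chen} Q.~Chen, \emph{Lower bounds on essential dimension for congruence covers of mixed Shimura varieties}, arXiv:2605.25628.

\bibitem{DSZZ} Q.~Deng, J.~Santos-Rodr\'iguez, S.~Zamora and X.~Zhao, \emph{Margulis lemma on $\RCD(K,N)$ spaces}, arXiv:2308.15215.

\bibitem{EGZ} P.~Eyssidieux, V.~Guedj and A.~Zeriahi, \emph{Singular K\"ahler--Einstein metrics}, J. Amer. Math. Soc. 22 (2009).

\bibitem{FS} N.~Fakhruddin and R.~Saini, \emph{Finite groups scheme actions and incompressibility of Galois covers: beyond the ordinary case}, Doc. Math. 27 (2022).

\bibitem{FKW} B.~Farb, M.~Kisin and J.~Wolfson, \emph{The essential dimension of congruence covers}, Compos. Math. 157 (2021).

\bibitem{FKW2} B.~Farb, M.~Kisin and J.~Wolfson, \emph{Essential dimension via prismatic cohomology}, Duke Math. J. 173 (2024).

\bibitem{FY} K.~Fukaya and T.~Yamaguchi, \emph{The fundamental groups of almost nonnegatively curved manifolds}, Ann. of Math. 136 (1992).

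\bibitem{GKMS} F.~Galaz-Garc\'ia, M.~Kell, A.~Mondino and G.~Sosa, \emph{On quotients of spaces with Ricci curvature bounded below}, J. Funct. Anal. 275 (2018).

\bibitem{GA} M.~Garcia-Armas, \emph{Strongly incompressible curves}, arXiv:1311.5635.

\bibitem{GPSS} B.~Guo, D.~H.~Phong, J.~Song and J.~Sturm, \emph{Sobolev inequalities on K\"ahler spaces}, arXiv:2311.00221.

\bibitem{GSS} B.~Guo, J.~Song and J.~Sturm, \emph{Ricci entropy, RCD structures and K\"ahler spaces}, arXiv:2609.28986.

\bibitem{HM} C.~Hacon and J.~McKernan, \emph{Boundedness of pluricanonical maps of varieties of general type}, Invent. Math. 166 (2006).

\bibitem{HMX} C.~Hacon, J.~McKernan and C.~Xu, \emph{ACC for log canonical thresholds}, Ann. of Math. 180 (2014).

\bibitem{Has} K.~Hashizume, \emph{On the non-vanishing conjecture and existence of log minimal models}, Publ. Res. Inst. Math. Sci. 54 (2018).

\bibitem{Kaz} D.~Kazhdan, \emph{On $\varepsilon$-representations}, Israel J. Math. 43 (1982).

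\bibitem{KZ} J.~Koll\'ar and Z.~Zhuang, \emph{Essential dimension of isogenies}, arXiv:2402.15362.

\bibitem{Mae} K.~Maehara, \emph{A finiteness property of varieties of general type}, Math. Ann. 262 (1983).

\bibitem{Nori} M.~V.~Nori, \emph{On subgroups of $\GL_n(\mathbb{F}_p)$}, Invent. Math. 88 (1987).

\bibitem{OA} OpenAI, \emph{Log abundance in characteristic zero}, preprint, 24 September 2026, github.com/openai/math.

\bibitem{PS} Yu.~Prokhorov and C.~Shramov, \emph{Jordan property for Cremona groups}, Amer. J. Math. 138 (2016).

\bibitem{Ram} K.~G.~Ramanathan, \emph{Discontinuous groups II}, Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. II (1964).

\bibitem{Rei} Z.~Reichstein, \emph{Compressions of group actions}, in Invariant theory in all characteristics, CRM Proc. Lecture Notes 35, Amer. Math. Soc., 2004.

\bibitem{Sch} W.~Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).

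\bibitem{Siu} Y.-T.~Siu, \emph{Extension of twisted pluricanonical sections with plurisubharmonic weight and invariance of semipositively twisted plurigenera for manifolds not necessarily of general type}, in Complex geometry (G\"ottingen, 2000), Springer, 2002.

\bibitem{Sz} G.~Sz\'ekelyhidi, \emph{Singular K\"ahler--Einstein metrics and RCD spaces}, arXiv:2408.10747.

\bibitem{Wei} B.~Weisfeiler, \emph{Strong approximation for Zariski-dense subgroups of semi-simple algebraic groups}, Ann. of Math. 120 (1984).

\end{thebibliography}

\end{document}
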